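# On the corrections to the 1/t decay of correlations in Sinai billiards with infinite horizon

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic expansion for the correlation function of any two Lipschitz functions of the velocity, in the Lorentz gas obtained by unfolding the square Sinai billiard. The leading term $c(R)/t$ is followed by infinitely many terms, of orders $t^{-3/2},t^{-7/4},t^{-15/8},\dots$. All coefficients are explicit functions of the radius $R$. When the terms are summed, the remainder is $t^{-2}$ up to a power of $\log t$.

## 1 Introduction

In this paper we prove that velocity correlations in the Sinai billiard with infinite horizon have an expansion
$$C(t)\sim c_0t^{-1}+c_1t^{-3/2}+c_2t^{-7/4}+c_3t^{-15/8}+\cdots,$$
with exponents accumulating at $-2$, and we compute every coefficient.

The leading $1/t$ law was observed numerically in [1,2]. Dahlqvist and Artuso [3] obtained a prefactor from the approximation of Baladi, Eckmann and Ruelle (BER) [4], treating successive free flights as independent. Dettmann [5] conjectured that the leading term comes from trajectories without collisions. The best published mixing rate for the flow that we know of is the bound $O(1/t)$ of Bálint, Butterley and Melbourne [6]. It requires smoothness along the flow and therefore excludes the velocity. Higher order terms have been found for a different quantity, the local limit theorem for the collision map [7].

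The mechanism behind our corrections is well known: a flight of length $L$ is typically followed by one of length about $\sqrt L$ in the same corridor [8,9,10]. We need the law of an entire sequence of such flights, with errors small enough to resolve each member.

Our result covers both observables of [3], namely $|v_x|$ in the billiard and $v_x$ in the Lorentz gas.

The proof keeps the BER idea of cutting a trajectory into intervals, but our intervals are the excursions of a Young tower [11,12]. For observables of zero mean, different intervals contribute only $t^{-2}$, up to logarithms. This step follows operator renewal theory [13,14]. High frequencies are controlled by Dolgopyat's method [15] and the contact structure, as in [16,17]; a combination of this kind was suggested in [6]. Inside one interval, we approximate the successive flights by an explicit Markov chain.

## 2 The expansion for the Sinai billiard

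Discs of radius $0<R<1/2$ are centred at the points of $\mathbb Z^2$, and a particle moves among them with unit velocity $\omega(t)$. This Lorentz gas is the unfolding of the unit square with a central disc, and $|v_x|$ has the same correlation function in both systems. Brackets denote the Liouville average over a cell. For functions $A,B$ of the velocity, with their means subtracted, put
$$C_{AB}(t)=\langle A(\omega(0))B(\omega(t))\rangle .$$

Each primitive vector $\mathbf q\in\mathbb Z^2$ with $|\mathbf q|<1/(2R)$ gives a corridor in the direction $\xi=\mathbf q/|\mathbf q|$. Let $\Xi$ be the finite set of these directions, with $\xi$ and $-\xi$ counted separately. Define
$$\ell_\xi=|\mathbf q|,\qquad d_\xi=\frac1{\ell_\xi}-2R,\qquad w_\xi=\frac{\ell_\xi d_\xi^2}{2\pi(1-\pi R^2)},\qquad t_\xi=\frac{Rd_\xi}{8\ell_\xi},\qquad \gamma_k=\prod_{j=1}^k\frac1{1-2^{-j}} .$$
We write $C,c$ for positive constants, depending on $R,A,B$, that may change from line to line.

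**Theorem.** *Let $A,B$ be Lipschitz functions on the circle with zero mean. As $t\to\infty$,*
$$C_{AB}(t)=\sum_{\xi\in\Xi}w_\xi A(\xi)B(\xi)\left[\frac1t+\frac{2t_\xi}{t^2}\sum_{k=1}^\infty\gamma_{k+1}\Big((t/t_\xi)^{2^{-k}}-1\Big)\right]+O(t^{-2}\log^ct).\tag{1}$$

Since $\gamma_k$ is bounded, it follows that for every $n\ge0$
$$C_{AB}(t)=\sum_{k=0}^nc_k\,t^{-2+2^{-k}}+O\big(t^{-2+2^{-n-1}}\big),\tag{2}$$
where
$$c_0=\sum_\xi w_\xi A(\xi)B(\xi),\qquad c_k=2\gamma_{k+1}\sum_\xi w_\xi\,t_\xi^{\,1-2^{-k}}A(\xi)B(\xi)\quad(k\ge1).$$

The proof occupies Sections 2.1–2.4.

### 2.1 The distribution of consecutive recurrence times

Let $M$ be the space of outgoing states on the disc, with arclength $r$ and reflection angle $\varphi$. We identify a state with the flight that it starts, of length $\tau$, direction $\omega$ and impact parameter $p$. The collision map $T$ preserves
$$d\mu=\frac{\cos\varphi\,dr\,d\varphi}{4\pi R}=\frac{d\omega\,dp}{4\pi R},\qquad\text{and}\qquad\bar\tau=\int\tau\,d\mu=\frac{1-\pi R^2}{2R}.$$

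Fix $\xi\in\Xi$, take it horizontal, and drop the index from $\ell$ and $d$. The discs form rows of period $\ell$, separated by empty strips of width $d$. Let a flight leave the disc at the origin along the line $\mathbf x\cdot(-\sin\theta,\cos\theta)=p$, where $0<\theta\le\theta_0$ and $\theta_0$ is a small constant. Negative angles are mirror images of this case.

If $R-p\ge\ell\sin\theta$, the flight hits the next disc of the same row. Otherwise it traverses the strip, and we call it a *crossing* of $\xi$ with angle $\theta$. The line penetrates the disc centred at $(X_j,1/\ell)$ to the depth
$$u_j=R+p-\ell^{-1}\cos\theta+X_j\sin\theta,\qquad X_{j+1}=X_j+\ell .\tag{3}$$
The crossing ends on the disc for which $0\le u_j<\ell\sin\theta$. Hence
$$X_j=d/\theta+O(1),\qquad \tau=d/\theta+O(1).\tag{4}$$
There is a $\tau_0$ such that every flight longer than $\tau_0$ is a crossing of exactly one $\xi$ ([18, §4.10], [19]).

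The crossings with a given direction form a parallel family of width $\ell\sin\theta$. Let $\langle\cdot\rangle_{\xi,\theta}$ denote the uniform average over the two families with angle $\theta$. Then
$$\int_{\text{crossings of }\xi}f\,d\mu=\frac{\ell}{2\pi R}\int_0^{\theta_0}\langle f\rangle_{\xi,\theta}\,\sin\theta\,d\theta .\tag{5}$$
In particular $\mu(\tau>L)=O(L^{-2})$.

A *beam* is a smooth piece of the curve in $M$ formed by reflecting parallel rays in a disc, or of a forward image of such a curve. Beams are unstable curves of uniformly bounded curvature [18, Ch. 4]. Along a beam $d\varphi/dr\ge1/R$ and $d\omega=dr/R+d\varphi$. Thus $\omega$ is a parameter comparable to arclength, and $|dp/d\omega|\le R\cos\varphi$.

We use the growth lemma in the following form [18, Theorem 5.52, Lemma 5.27, Remark 5.59]. Divide $M$ into the usual homogeneity strips, on the $k$-th of which $\cos\varphi\asymp k^{-2}$. Take a beam inside one strip, iterate it $n$ times, and cut it at singularities and strip boundaries after each step. Then the sum, over the resulting pieces, of the maximal Jacobian of $T^{-n}$ along the piece is bounded, uniformly in the beam and in $n$.

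**Lemma 1.** *For every beam $W$, every $n\ge0$ and every $L\ge\tau_0$,*
$$\int_W1_{\{\tau\circ T^n>L\}}\,d\omega\le C/L .$$

*Proof.* For $n=0$ this follows from (4), since $\omega$ must lie within $C/L$ of $\Xi$. For a beam inside one strip, the growth lemma then gives the claim for all $n$.

For a general $W$, cut $TW$ into smooth pieces lying in single strips. It suffices to show that the maxima of $|d\omega/d\omega_1|$ on these pieces have a bounded sum, where the index 1 refers to the next collision.

Let $\mathbf c$ be the centre of the next disc relative to the present one, and $D=\pm R\sin\varphi_1$ its signed distance from the flight. Then $|dD/d\omega|\ge\mathbf c\cdot\omega-R\cos\varphi\ge\tau$. Hence
$$|d\omega/d\omega_1|\le|d\omega/d\varphi_1|\le R\cos\varphi_1/\tau .$$
A beam meets each singularity curve at most once. So each strip contains a bounded number of pieces with $i-1<\tau\le i$. A long flight arrives at depth $O(1/\tau)$, so $\cos\varphi_1\le C\tau^{-1/2}$. The sum is therefore at most $C\sum_{i\ge1}i^{-1}\sum_{k\ge ci^{1/4}}k^{-2}<\infty$. ∎

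Suppose a beam consists of crossings of $\xi$. Its *cells* are the sets of angles on which the target disc is fixed. By (3) and (4), $u_j$ increases with $\theta$, and on its cell
$$du_j/d\theta=d/\theta+O(1).\tag{6}$$
The cells are therefore intervals. All except the two outermost are *complete*, meaning that $u_j$ runs from $0$ to $\ell\sin\theta$. A complete cell has length $(\ell\theta^2/d)(1+O(\theta))$.

A *landing* of angle $\theta$ is the image under $T$ of either of two probability measures: the uniform measure on a parallel family of crossings with angle $\theta$, or the normalized measure $d\theta$ on a complete cell containing $\theta$. Put $\kappa=8\ell/R=d/t_\xi$.

**Lemma 2.** *A landing of angle $\theta$ lies on a beam. Let $\alpha$ be the outgoing angle with $\xi$, counted positive towards the corridor.*

1. *The angle $\alpha$ ranges over an interval $(\alpha_-,\alpha_+)$, with $-C\theta\le\alpha_-<0$ and $\alpha_+=\sqrt{\kappa\theta}+O(\theta)$. Its density is $2\alpha/(\kappa\theta)+O(1)$.*
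2. *The outgoing flights with $2\theta\le\alpha\le\theta_0$ are crossings of $\xi$.*
3. *For any cell, complete or not, the image of the measure $d\theta$ has density $O(\theta^{3/2})$ in $\alpha$.*

*Proof.* A flight arriving at depth $u$ is deflected by an angle $\delta$ with $u=R(1-\cos(\delta/2))$. It leaves at the same depth, with $\alpha=\delta-\theta$. Thus $\delta$ ranges from $0$ to $\sqrt{\kappa\theta}\,(1+O(\theta))$, and $du=\frac14R\delta\,(1+O(\theta))\,d\delta$.

For both kinds of landing, $u$ has density $(1+O(\theta))/(\ell\theta)$. On a cell, (6) gives $d\theta/d\delta=O(\theta^{3/2})$, so $d\alpha/d\delta=1+O(\theta)$. This proves (3) of the lemma, and shows that $\alpha$ has density $2\delta(1+O(\theta))/(\kappa\theta)$, which proves (1). If $\alpha\ge2\theta$, then $u<\ell\sin\alpha$, which is the condition for a crossing. ∎

The lemma suggests the Markov operator
$$\mathcal Kh(\theta)=\int_0^{\sqrt{\kappa\theta}}h(\alpha)k_\theta(\alpha)\,d\alpha,\qquad k_\theta(\alpha)=\frac{2\alpha}{\kappa\theta}.$$
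It maps $\theta^{-s}$ to $(1-s/2)^{-1}(\kappa\theta)^{-s/2}$. Starting from $H_0=d/\theta$, we get
$$H_n(\theta):=\mathcal K^nH_0(\theta)=\gamma_n\,t_\xi\,(\kappa/\theta)^{2^{-n}}.\tag{7}$$

For $L>0$ let $h_0=1_{(0,d/L)}$ and $h_n=\mathcal K^nh_0$. Then $0\le h_n\le1$ and $\int_0^\infty h_n\,dL=H_n$. Since $h_0\le H_0/L$ and $h_1\le t_\xi H_0/L^2$,
$$h_n(\theta)\le C\min\big(\theta^{-1/2}L^{-1},\ \theta^{-1}L^{-2}\big)\qquad(n\ge1,\ \theta\le\theta_0).\tag{8}$$
For $n\ge1$, $h_n$ is nonincreasing and $\theta h_n$ is nondecreasing. So the relative variation of $h_n$ on a cell of angle $\theta$ is $O(\theta)$.

Let $E_{\xi'}(L)$ be the set of crossings of $\xi'$ that are longer than $L$.

**Proposition 3.** *There is a $C_0$ such that, for every landing $\Gamma$ of $\xi$ with angle $\theta$, every $\xi'\in\Xi$, $n\ge1$ and $L\ge\tau_0$,*
$$\big|\Gamma\big(T^{-(n-1)}E_{\xi'}(L)\big)-\delta_{\xi\xi'}h_n(\theta)\big|\le C_0n/L .$$

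*Proof.* Write $f_n=1_{E_{\xi'}(L)}\circ T^n$ and $g_n=\delta_{\xi\xi'}h_n$. We compare $\Gamma(f_n)$ with $g_{n+1}(\theta)$ by induction on $n\ge0$. No implied constant below depends on $n$ or $C_0$.

By Lemmas 1 and 2 and by (8), both quantities are $O(\theta^{-1/2}/L)$. We may therefore assume that $\theta$ is so small that $a=\sqrt{\kappa\theta}$ satisfies $\theta\ll a\ll\theta_0$. By Lemma 1, the $O(1)$ part of the density and the range $\alpha<2\theta$ contribute $O(1/L)$. Thus
$$\Gamma(f_n)=\int_{2\theta}^{\alpha_+}f_nk_\theta\,d\alpha+O(1/L),\qquad g_{n+1}(\theta)=\int_0^ag_nk_\theta\,d\alpha .$$

Let $n=0$. Both integrands vanish for $\alpha>C/L$, so both are $O(1/(L\theta))$. The two domains differ by a set of length $O(\theta)$. By (4), $f_0=g_0$ except on an interval of length $O(L^{-2})$ around $d/L$. This interval meets the domain only if $L^{-2}=O(\theta)$. The total error is $O(1/L)$.

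Let $n\ge1$. The flights with $2\theta<\alpha<\alpha_+$ are crossings, so we can divide them into cells. Keep the complete cells contained in $(2\theta,\min(a,\alpha_+))$. What remains of either domain lies in $(0,3\theta)$ or within $O(\theta)$ of $a$.

- On the first part $k_\theta=O(1)$, so it contributes $O(1/L)$, by Lemma 1 and (8).
- The second part meets $O(1)$ cells. By Lemmas 1 and 2(3), each contributes $O(\theta^{-1/2}a^{3/2}/L)=O(1/L)$ to the first integral. By (8), the same bound holds for the second integral.

On a retained cell $J$ with angle $\alpha_J$, the mean of $f_n$ equals $\Gamma_J(f_{n-1})$ for a landing $\Gamma_J$. By induction, this is within $C_0n/L$ of $g_n(\alpha_J)$. Both numbers are $O(\alpha_J^{-1/2}/L)$, while $k_\theta$ and $g_n$ have relative variation $O(\alpha_J)$ on $J$. Hence
$$\Big|\int_J(f_n-g_n)k_\theta\,d\alpha\Big|\le\frac{C_0n+C}{L}\int_Jk_\theta\,d\alpha .$$
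The integrals on the right sum to at most 1. The induction closes if $C_0$ is large enough. ∎

Two consequences will be used. Let $\tau'=\min(\tau,t^3)$, let $B$ be any Lipschitz function of $\omega$, and let $n\ne0$. Then
$$\big\langle1_{\{\tau\circ T^n>L\}}\big\rangle_{\xi,\theta}\le C\big(\theta^{-1}L^{-2}+|n|L^{-1}\big)\qquad(L>0),\tag{9}$$
$$\big\langle(\tau'B)\circ T^n\big\rangle_{\xi,\theta}=B(\xi)H_{|n|}(\theta)+O\big(|n|\log t+\theta^{-1}t^{-3}\big).\tag{10}$$
For $n>0$, (9) follows from Proposition 3 and (8), and is trivial when $L<\tau_0$. For (10), note that (4) gives
$$\tau'B=\sum_{\xi'}B(\xi')\int_{\tau_0}^{t^3}1_{E_{\xi'}(L)}\,dL+O(1).$$
Integrate Proposition 3 over $L$, and use (8) for the range $L>t^3$. Time reversal gives the case $n<0$.

### 2.2 Correlation functions and the division into intervals

We use Young's construction [11], carried out for infinite horizon by Chernov [12]; see also [6, §9]. It provides a countable alphabet, the two-sided shift $F$ with an invariant probability measure $\nu$, a function $N=N(z_0)\ge1$, and an almost everywhere defined map $\pi$ from sequences $z$ to $M$.

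Write $z=(y,x)$, with past $y=(z_i)_{i<0}$ and future $x=(z_i)_{i\ge0}$. Let $\nu^-$ and $\nu^+$ be their laws, and put $\nu(a)=\nu(z_0=a)$. Let $x\wedge x'$ and $y\wedge y'$ count the symbols, starting from the present, on which two futures or two pasts agree. For some $\lambda<1$ the following hold.

**(Y1)** We have $\pi\circ F=T^N\circ\pi$ and $\nu(N>n)\le Ce^{-cn}$. With $\bar N=\int N\,d\nu$,
$$\int\sum_{j<N}f(T^j\pi z)\,d\nu=\bar N\int f\,d\mu .$$

**(Y2)** The conditional probability $g(ax)$ that $z_{-1}=a$, given the future $x$, is comparable to $\nu(a)$, and $|\log g(ax)-\log g(ax')|\le C\lambda^{x\wedge x'}$.

Consequently the conditional laws $\nu_x$ of the past satisfy $|\log(d\nu_x/d\nu_{x'})|\le C\lambda^{x\wedge x'}$, and $\nu$ is comparable to $\nu^-\times\nu^+$. The operator $\mathcal Pv(x)=\sum_ag(ax)v(ax)$ has a spectral gap on Lipschitz functions for each metric $\vartheta^{x\wedge x'}$ with $\lambda\le\vartheta<1$.

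**(Y3)** The point $\pi(y,x)$ is the intersection of an unstable curve $W^u(y)$ with a stable curve $W^s(x)$. These curves cross a fixed small rectangle in $M$, and two of the same type coincide or are disjoint there. For all $n\ge0$, $T^n$ is smooth on $W^s$ and $T^{-n}$ on $W^u$, and the images have length at most $C\lambda^n$.

The *interval* of $z$ consists of the $N$ flights starting from $\pi z$. Let $\omega_j$ be their directions, $s_j$ the collision times, and $\Delta=s_N$ the total length.

Suppose $z_i=z_i'$ for $|i|\le k$, where $k\ge0$. Compare both points with the one having the past of $z$ and the future of $z'$. By (Y3), $T^j\pi z$ and $T^j\pi z'$ are within $C\lambda^k(\lambda^j+\lambda^{N-j})$ of each other for $0\le j\le N$, and the same discs are hit. Therefore
$$|\omega_j(z)-\omega_j(z')|+|s_j(z)-s_j(z')|\le C\lambda^k .\tag{11}$$
We extend these functions by continuity to all sequences.

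Splitting according to whether $N>C\log L$, (Y1) gives $\int_{\Delta>L}N\,d\nu\le CL^{-2}\log^3L$ for $L\ge2$. Hence
$$\int N\Delta^{2-\epsilon}\,d\nu\le C\epsilon^{-4}\qquad(0<\epsilon\le1/2).\tag{12}$$

Let $A(z,s)$ be the value of $A$ at time $s$ in the interval of $z$. By (Y1), the measure $d\nu\,ds/\bar\Delta$, with $\bar\Delta=\bar N\bar\tau$, projects to the Liouville measure. So $C_{AB}=\sum_{n\ge0}\rho_n$, where $\rho_n(t)$ is the contribution of trajectories on which exactly $n$ intervals end during $(0,t]$. In particular
$$\rho_0(t)=\frac1{\bar\Delta}\int I\,d\nu,\qquad I(z)=\int_0^{(\Delta-t)_+}A(z,s)B(z,s+t)\,ds .\tag{13}$$

### 2.3 Correlations between different intervals

We show that $\rho_*=\sum_{n\ge1}\rho_n$ belongs to the remainder in (1).

First we apply Sinai's cohomological reduction. Let $z^*$ be $z$ with its past replaced by a fixed one, and put
$$\chi(z)=\sum_{n\ge0}\big[\Delta(F^nz)-\Delta(F^nz^*)\big],\qquad\tilde\Delta=\Delta-\chi+\chi\circ F .$$
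By (11), $\chi$ is bounded, and $\tilde\Delta$ depends only on the future. After increasing $\lambda$, the functions $\chi$, $\chi\circ F$ and $\tilde\Delta$ also satisfy (11). Set $\eta=1/20$, $\vartheta=\lambda^{\eta/2}$ and $b_+=2+|b|$.

*Test functions* are functions $\phi(y)$ that are Lipschitz for the metric $\vartheta^{y\wedge y'}$. Let $\mathcal B$ be the Banach space of maps $x\mapsto f_x$ into the dual of the test functions that are Lipschitz for $\vartheta^{x\wedge x'}$. Similar spaces are used in [20]. By (Y2), $f^0=(\nu_x)$ belongs to $\mathcal B$. For a function $h(z)$ define
$$(\mathcal L[h]f)_x(\phi)=\sum_ag(ax)\,f_{ax}\big(y\mapsto h(y,ax)\phi(ya)\big),\qquad\mathsf m(f)=\int f_x(1)\,d\nu^+ .$$
The operator $\mathcal L[h]$ multiplies by $h$ and pushes forward by $F$. Thus
$$\mathsf m\big(\mathcal L[h_n]\cdots\mathcal L[h_0]f^0\big)=\int\prod_jh_j\circ F^j\,d\nu .\tag{14}$$

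Let $\|h\|_a$ be the supremum of $|h|$ on $\{z_0=a\}$, plus the best constant in (11) for $h$ on that set, with $\vartheta^2$ in place of $\lambda$. A double difference of $h$, with pasts agreeing on $j$ symbols and futures on $k$, is at most $C\|h\|_a\min(\vartheta^{2j},\vartheta^{2k})\le C\|h\|_a\vartheta^{j+k}$. Together with (Y2) this gives
$$\|\mathcal L[h]\|\le C\sum_a\nu(a)\|h\|_a .\tag{15}$$

Put $\mathcal L_b=\mathcal L[e^{-ib\tilde\Delta}]$ and $\mathcal P_bv=\mathcal P(e^{-ib\tilde\Delta}v)$.

**Lemma 4.** *The powers $\mathcal L_0^n$ converge exponentially fast to the projection $f\mapsto\mathsf m(f)f^0$. For each $b_0>0$ there is a $C$ such that $\sum_n\|\mathcal L_b^n\|\le Cb_+^{4\eta}$ whenever $|b|\ge b_0$.*

*Proof.* *Reduction to $\mathcal P_b$.* Summing over words $\mathbf a$ of length $n$, we have
$$(\mathcal L_b^nf)_x(\phi)=\sum_{\mathbf a}G_{\mathbf a}(x)\,f_{\mathbf ax}\big(\phi(\,\cdot\,\mathbf a)\big),\qquad\mathcal P_b^nv(x)=\sum_{\mathbf a}G_{\mathbf a}(x)\,v(\mathbf ax).$$
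The weights satisfy $\sum|G_{\mathbf a}|=1$ and $\sum|G_{\mathbf a}(x)-G_{\mathbf a}(x')|\le Cb_+^\eta\vartheta^{x\wedge x'}$. Here we used $|e^{i\alpha}-1|\le2|\alpha|^\eta$. Hence $\|\mathcal L_b^n\|\le Cb_+^\eta$.

The function $\phi(\,\cdot\,\mathbf a)$ differs from a constant by a test function of norm at most $2\vartheta^n\|\phi\|$. So on the subspace $\mathcal B_0=\{f:f_x(1)\equiv0\}$, the norm of $\mathcal L_b^n$ is at most $Cb_+^\eta\vartheta^n$. With $v(x)=f_x(1)$, the difference $\mathcal L_b^nf-(\mathcal P_b^nv)f^0$ lies in $\mathcal B_0$. Applying $\mathcal L_b^n$ again gives
$$\big\|\mathcal L_b^{2n}f-\mathcal L_b^n\big((\mathcal P_b^nv)f^0\big)\big\|\le Cb_+^{2\eta}\vartheta^n\|f\| .\tag{16}$$
For $b=0$, the spectral gap of $\mathcal P$ and the identity $\mathcal L_0f^0=f^0$ give the first assertion.

*An oscillatory integral.* Fix a typical future $x_*$ and put
$$\Psi(y,x)=\sum_{k\ge1}\big[\tilde\Delta(F^{-k}(y,x))-\tilde\Delta(F^{-k}(y,x_*))\big].$$
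Fix $y,y'$. The function $D(x)=\Psi(y,x)-\Psi(y',x)$ is the alternating sum of $\tilde\Delta$ along the full orbits of $(y,x)$, $(y,x_*)$, $(y',x_*)$ and $(y',x)$, since the forward terms cancel. The coboundary telescopes, so $D$ is also the alternating sum of $\tau$ along the corresponding four billiard orbits.

With $\varpi=\sin\varphi\,dr$ we have $d\tau=\pm(T^*\varpi-\varpi)$. Sum this forwards along the two stable sides, and backwards along the two unstable sides, of the quadrilateral with these corners. The result is $D=\pm\oint\varpi$. By Stokes' theorem, $|D(x)-D(x')|$ is $4\pi R$ times the $\mu$-measure of the quadrilateral bounded by $W^u(y)$, $W^u(y')$, $W^s(x)$ and $W^s(x')$. This is the familiar area formula for the temporal distance [17].

Let $\nu^-[y,y']$ and $\nu^+[x,x']$ be the measures of the pasts and futures whose curves lie between the indicated ones. By (Y1), $\pi_*\nu\le\bar N\mu$. With (Y2) this gives
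$$|D(x)-D(x')|\ge c\,\nu^-[y,y']\,\nu^+[x,x'] .$$
It also shows that no single curve has positive measure. Hence $\nu^-[y,y']>0$ for almost every pair, and for such a pair the law of $D$ under $\nu^+$ has a bounded density.

By the Riemann–Lebesgue lemma and dominated convergence, the function
$$\zeta(b)=\iint\Big|\int e^{-ibD(x)}\,d\nu^+(x)\Big|\,d\nu^-(y)\,d\nu^-(y')$$
tends to 0 at infinity. It is continuous, and less than 1 for $b\ne0$. Therefore $\sup_{|b|\ge b_0}\zeta(b)<1$.

*Contraction.* The bounds on the weights give $\mathrm{Lip}(\mathcal P_b^nv)\le C_1b_+^\eta\|v\|_\infty+\vartheta^n\,\mathrm{Lip}(v)$. Put
$$\|v\|_b=\max\big(\|v\|_\infty,\ \mathrm{Lip}(v)/(2C_1b_+^\eta)\big).$$
Then $\|\mathcal P_b^n\|_b\le3/2$ for all $n$.

Let $\|v\|_b\le1$. In the sum defining $\mathcal P_b^nv(x)$, replace $x$ by $x_*$ in the argument of $v$, and use $\Psi$ for the phase. This gives
$$\mathcal P_b^nv(x)=\int e^{-ib\Psi(y,x)}v_n(y)\,d\nu_x(y)+O(b_+\vartheta^n),$$
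where $|v_n|\le1$ and $v_n$ does not depend on $x$. Since $\nu_x\ge c\nu^-$, the Cauchy–Schwarz inequality in $x$ yields
$$\|\mathcal P_b^nv\|_{L^1}\le1-c+c\sqrt{\zeta(b)}+O(b_+\vartheta^n).$$
The spectral gap of $\mathcal P$ gives
$$\|\mathcal P_b^{2n}v\|_\infty\le\big\|\mathcal P^n|\mathcal P_b^nv|\big\|_\infty\le\|\mathcal P_b^nv\|_{L^1}+Cb_+^\eta e^{-cn}.$$
Thus $\|\mathcal P_b^{2n}\|_b\le1-c$ for $n=\lceil C\log b_+\rceil$, uniformly in $|b|\ge b_0$. It follows that $\sum_n\|\mathcal P_b^n\|\le Cb_+^\eta\log b_+$ in the Lipschitz norm. Now (16) and $\|\mathcal L_b^n\|\le Cb_+^\eta$ give the second assertion. ∎

**Proposition 5.** $\rho_*(t)=O(t^{-2}\log^ct)$.

*Proof.* *The Fourier transform.* Define
$$U_b=e^{-ib\chi\circ F}\int_0^\Delta e^{-ib(\Delta-s)}A(z,s)\,ds,\qquad V_b=e^{ib\chi}\int_0^\Delta e^{-ibs}B(z,s)\,ds ,$$
and put $\mathcal U_b=\mathcal L[U_b]f^0$ and $\mathcal V_b=\mathsf m\circ\mathcal L[V_b]$. By (Y2), the functions $\rho_n$ with $n\ge1$ are bounded in $L^1(0,\infty)$. By (14),
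$$\int_0^\infty e^{-ibt}\rho_n(t)\,dt=\bar\Delta^{-1}\,\mathcal V_b\,\mathcal L_b^{n-1}\,\mathcal U_b .$$

The observables are constant on each flight. Hence $bU_b$ and $bV_b$ are sums of $2N$ terms $Ge^{-ib\psi}$, where $G$ is bounded, $|\psi|\le C\Delta$, and both $G$ and $\psi$ satisfy (11). For $j=0,1,2$, the $j$-th derivative in $b$ of such a term has $\|\cdot\|_a$-norm at most $Cb_+^\eta\sup_{z_0=a}\Delta^j$.

Interpolating, and using (12) and (15), we find that on unit intervals around $b$
$$\mathcal L_b,\quad b\,\mathcal U_b,\quad b\,\mathcal V_b\quad\text{have }C^{2-\epsilon}\text{ norm at most }C\epsilon^{-4}b_+^\eta .\tag{17}$$
From now on, all constants are independent of $\epsilon\in(0,1/4]$.

Choose $b_0$ small. For $|b|\le4b_0$, perturbation theory gives a simple eigenvalue $\Lambda_b=1-ib\bar\Delta+o(b)$ of $\mathcal L_b$, with projection $\Pi_b$. The rest of the spectrum stays in a fixed disc of radius less than 1. We have
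$$(1-\mathcal L_b)^{-1}=(1-\Lambda_b)^{-1}\Pi_b+\mathcal Q_b .$$
By (17) and the Cauchy formula, $\Lambda_b$, $\Pi_b$ and $\mathcal Q_b$ have $C^{2-\epsilon}$ norms at most $C\epsilon^{-c}$.

*Low frequencies.* Write $f\in S^m$ if, for every $\beta\le2b_0$, the function $b\mapsto f(\beta b)$ has $C^{2-\epsilon}$ norm at most $C\epsilon^{-c}\beta^m$ on $1/2\le|b|\le2$. Exponents add under multiplication. If $f$ has $C^{2-\epsilon}$ norm at most $C\epsilon^{-c}$, then $f-f(0)\in S^1$ and $f-f(0)-bf'(0)\in S^{2-\epsilon}$. Hence (17) gives
$$\mathcal U_b-\mathcal U_0\in S^{1-\epsilon},\qquad\mathcal V_b-\mathcal V_0\in S^{1-\epsilon},\qquad(1-\Lambda_b)^{-1}\in S^{-1}.$$

Since $A$ and $B$ have zero mean, $\Pi_0\mathcal U_0=0$ and $\mathcal V_0\Pi_0=0$. So both $\Pi_b\mathcal U_b$ and $\mathcal V_b\Pi_b$ lie in $S^{1-\epsilon}$. Therefore the function
$$\Phi(b)=\bar\Delta^{-1}\mathcal V_b(1-\mathcal L_b)^{-1}\mathcal U_b$$
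equals a constant plus an element of $S^{1-2\epsilon}$.

*High frequencies.* Let $|b|\ge b_0$. The resolvent $G=(1-\mathcal L_b)^{-1}$ satisfies $G'=G\mathcal L_b'G$. By Lemma 4 and (17), its $C^{2-\epsilon}$ norm on unit intervals is at most $C\epsilon^{-c}b_+^{14\eta}$. The corresponding norm of $\Phi$ is at most $C\epsilon^{-c}b_+^{16\eta-2}=C\epsilon^{-c}b_+^{-6/5}$, which is summable.

*Inversion.* For $1/2\le r<1$, the transform of $\sum_{n\ge1}r^{n-1}\rho_n$ is $\Phi$ with $\mathcal L_b$ replaced by $r\mathcal L_b$. Near zero, $|1-r\Lambda_b|\ge c|b|$, and elsewhere Lemma 4 applies uniformly in $r$. So these transforms converge to $\Phi$ in $L^1$ as $r\uparrow1$. The functions themselves converge boundedly to $\rho_*=C_{AB}-\rho_0$, which is continuous for $t>0$. Thus
$$\rho_*(t)=\frac1{2\pi}\int e^{ibt}\Phi(b)\,db .$$

A $C^{2-\epsilon}$ function supported in a bounded interval has a Fourier transform bounded by $Ct^{-2+\epsilon}$ times its norm. Use a smooth partition of unity, with unit pieces at high frequency and dyadic pieces $|b|\asymp\beta$ at low frequency. The constant part of $\Phi$ near zero, smoothly cut off, has a rapidly decaying transform. We obtain
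$$|\rho_*(t)|\le C\epsilon^{-c}\Big(t^{-2+\epsilon}+\sum_{\beta}\beta^{2-2\epsilon}\min\big(1,(\beta t)^{-2+\epsilon}\big)\Big)\le C\epsilon^{-c}\,t^{-2+2\epsilon}\log t .$$
Take $\epsilon=1/\log t$. ∎

### 2.4 Correlations within one interval

It remains to evaluate (13). Let $m=\lceil C_2\log t\rceil$, with $C_2$ large, and define on $M$
$$G=1_{\{\tau>t\}}\Big[(\tau-t)AB+B\sum_{n=1}^m(\tau A)\circ T^{-n}+A\sum_{n=1}^m(\tau B)\circ T^n\Big].$$

**Lemma 6.** $\displaystyle\rho_0(t)=\bar\tau^{-1}\int G\,d\mu+O(t^{-2}\log^ct)$.

*Proof.* By (Y1), we must compare $I(z)$ with $\sum_{j<N}G(T^j\pi z)$ in $L^1(\nu)$. Both $\tau$ and $G/m$ are bounded in $L^{3/2}(\mu)$. By Hölder's inequality and (Y1), intervals with $N>m$ contribute $O(t^{-3})$ to either side. Assume from now on that $N\le m$.

Let $I'$ be the sum $\sum_{j<N}G(T^j\pi z)$ with all flights outside the interval of $z$ omitted. The omitted terms are bounded by
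$$Cm\,1_{\{\Delta>t\}}\sum_{1\le|i|\le m}\Delta\circ F^i .$$
By (Y2) and (11), their integral is at most $Cm^2\nu(\Delta>t-C)=O(t^{-2}\log^ct)$.

Let $\tau_*$ be the length of a longest flight in the interval. At that flight, $\Delta-\tau_*$ is at most $S=\sum_{1\le|n|\le m}\tau\circ T^n$. By (9),
$$\langle1_{\{S>L\}}\rangle_{\xi,\theta}\le Cm^3\big(\theta^{-1}L^{-2}+L^{-1}\big).\tag{18}$$
There are three cases.

*Case 1: $\tau_*>t$ and $\Delta-\tau_*\le t$.* If $s$ precedes the long flight, then $s+t$ lies in it. If $s+t$ follows the long flight, then $s$ lies in it. For the remaining values of $s$, a set of length $\tau_*-t$, both times lie in it. So $I=I'$ exactly.

*Case 2: $\tau_*>t$ and $\Delta-\tau_*>t$.* Here $|I|+|I'|\le Cm^2\tau_*$. By (Y1), (4), (5) and (18), the contribution is at most
$$Cm^2\int_{\tau>t,\,S>t}\tau\,d\mu\le Cm^5\int_0^{C/t}\min\big(1,\ \theta^{-1}t^{-2}+t^{-1}\big)\,d\theta\le Cm^5t^{-2}\log t .$$

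*Case 3: $\tau_*\le t$.* Here $I'=0$ and $|I|\le C(\Delta-t)_+$. This vanishes unless $\tau_*\ge t/m$, and we have $\Delta\le mt$. The contribution is therefore at most
$$C\int_0^{mt}\mu\big(\max(t-L,\,t/m)\le\tau\le t,\ S>L\big)\,dL .$$
By (4) and (5), the condition on $\tau$ confines the flight to crossings with angles $\theta\ge c/t$, of total measure at most $Cm^2(1+L)t^{-3}$. The range $L\le1$ gives $O(m^2t^{-3})$. By (18), the rest is at most
$$Cm^5t^{-3}\int_1^{mt}(t/L+1)\,dL\le Cm^6t^{-2}.\qquad∎$$

We now compute $\int G\,d\mu$ using (5), noting that $\ell/(2\pi R\bar\tau)=2w_\xi/d^2$.

On a crossing, $(\tau-t)_+AB=(d/\theta-t)_+A(\xi)B(\xi)+O(1)$, and both sides vanish unless $\theta=O(1/t)$. So the first term of $G$ contributes to $\rho_0$, for each $\xi$,
$$\frac{2w_\xi}{d^2}A(\xi)B(\xi)\int_0^{d/t}\Big(\frac d\theta-t\Big)\theta\,d\theta+O(t^{-2})=\frac{w_\xi A(\xi)B(\xi)}t+O(t^{-2}).$$

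In each of the other $2m$ terms, replace $\tau\circ T^{\pm n}$ by $\tau'\circ T^{\pm n}$. By invariance of $\mu$, this costs $O(t^{-3})$. Next, replace the condition $\tau>t$ by $\theta<d/t$, replace the observable on the long flight by its value at $\xi$, and replace $\sin\theta$ by $\theta$. By (4), (5) and (10), these changes cost $O(t^{-5/2})$.

By (10) and (7), each of the two terms with index $n$ then contributes, up to $O(t^{-2}\log^2t)$,
$$\frac{2w_\xi}{d^2}A(\xi)B(\xi)\int_0^{d/t}H_n(\theta)\,\theta\,d\theta=w_\xi A(\xi)B(\xi)\,\frac{t_\xi}{t^2}\,\gamma_{n+1}\,(t/t_\xi)^{2^{-n}} .$$
Finally,
$$\sum_{n=1}^m\gamma_{n+1}(t/t_\xi)^{2^{-n}}=\sum_{n=1}^\infty\gamma_{n+1}\big((t/t_\xi)^{2^{-n}}-1\big)+O(m).$$
Together with Lemma 6 and Proposition 5, this proves the Theorem. ∎

### 2.5 Correlations in the Lorentz gas and comparison with the BER approximation

For an autocorrelation function, every coefficient in (2) is strictly positive, unless the observable equals its mean in all corridor directions. In that exceptional case, (1) gives decay at the rate $O(t^{-2}\log^ct)$.

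For $v_x$, the fourfold symmetry gives $c_0=\frac12\sum_\xi w_\xi$, which is the prefactor predicted in [3]. If $R\ge1/\sqrt8$, only the axial corridors are open. With $t_*=R(1-2R)/8$, we then have
$$C_{v_xv_x}(t)\sim\frac{(1-2R)^2}{\pi(1-\pi R^2)}\left[\frac1t+\frac{16}3\,\frac{t_*^{1/2}}{t^{3/2}}+\frac{128}{21}\,\frac{t_*^{3/4}}{t^{7/4}}+\frac{2048}{315}\,\frac{t_*^{7/8}}{t^{15/8}}+\cdots\right].$$

For $|v_x|$, the prefactor in [3] is $\sum_\xi w_\xi$ times the variance $\frac12-\frac4{\pi^2}\approx0.095$. The Theorem replaces this variance by the $w_\xi$-weighted mean of $(|\xi_x|-2/\pi)^2$. For $R\ge1/\sqrt8$, that mean is $\frac12-\frac2\pi+\frac4{\pi^2}\approx0.269$.

The mean square displacement equals $4\int_0^t(t-s)C_{v_xv_x}(s)\,ds$. Inserting (2), we obtain a constant $D_1$ such that, for every $n$ and every $R$,
$$\big\langle|\mathbf x(t)-\mathbf x(0)|^2\big\rangle=4c_0\,t\log t+D_1t-\sum_{k=1}^n\frac{4c_k}{2^{-k}(1-2^{-k})}\,t^{2^{-k}}+O\big(t^{2^{-n-1}}\big).$$

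## 3 Concluding remarks

Two refinements of the BER approximation were proposed at the end of [3], and both appear in (1). Evaluating the observable along the corridors, instead of isotropically, corrects the leading coefficient. Joining consecutive flights in one corridor produces all the further terms. The $k$-th correction comes from the $k$-th flight before or after the longest one.

We have not determined the terms at order $t^{-2}$, where correlations between different intervals may enter, and we have not optimized the power of the logarithm. Our constants are not uniform as $R\to0$. Observables that depend on position, and scatterers that are not circular, are not treated here.
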